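# A power saving in the exponent for the height of $S$-integral points on elliptic curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E$ be an elliptic curve over a number field $K$, let $S$ be a finite set of primes of $K$, and put $\Sigma_S=\sum_{v\in S}\log \mathrm Nv$. Bosser and Surroca bounded the logarithmic height of the $S$-integral points of $E$ by $\exp(O(\Sigma_S))$. We prove the bound $\exp(O(\Sigma_S^{0.54}))$, with explicit dependence on $K$. A recent preprint on smooth shifted primes lowers $0.54$ to $1/2+\varepsilon$. We also prove an effective subexponential bound that does not involve a Mordell–Weil basis.

## 1. Introduction

Fix a number field $K_0$ and an elliptic curve $E:y^2=x^3+Ax+B$ with $A,B\in O_{K_0}$. Put $\Delta=-16(4A^3+27B^2)$. Let $K\supset K_0$ be a number field of degree $d$ and absolute discriminant $D_K$, and let $S$ be a finite set of finite places of $K$. Put
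$$\delta=d+\log D_K,\qquad \Sigma_S=\sum_{v\in S}\log \mathrm Nv,\qquad \Sigma=\max\{16,\Sigma_S\}.$$
A point $Q\in E(K)\setminus\{O\}$ is *$S$-integral* if $x(Q)\in O_{K,S}$. We write $h_x(Q)=h(x(Q))$, where $h(\cdot)$ is the absolute logarithmic Weil height. Put $\log^+=\max\{0,\log\}$ and $\log^*=\max\{1,\log\}$, and let $\log^*_j$ be the $j$-th iterate of $\log^*$.

### Known results

Suppose $E(K)$ has rank $r\ge1$. (In rank $0$, $h_x$ is bounded in terms of $E$.) Let $Q_1,\dots,Q_r$ be a basis modulo torsion, let $\mathrm{Reg}$ be the regulator, and put $\hat H=\max_i\hat h(Q_i)$. Bosser and Surroca [BS, Theorem 3.1] proved that every $S$-integral point satisfies
$$h_x(Q)\le C_{E,K}\exp\{(8r^2+\kappa dr)\Sigma_S\}.\tag{1}$$
Here $\kappa$ is a sufficiently large effective constant depending only on $E/K_0$, and
$$\begin{aligned}C_{E,K}={}&\kappa^{r^2}r^{2r^2}d^{9r+15}(\log^*d)^{r+6}(\log^*\hat H)^{r+7}(\log_2^*\hat H)^2\prod_{i=1}^r\max\{1,\hat h(Q_i)\}\\&\times\log^*(\mathrm{Reg}^{-1})\,\big(\log_2^*(\mathrm{Reg}^{-1})\big)^2\,\log_3^*(\mathrm{Reg}^{-1}).\end{aligned}$$

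Bounds that need no Mordell–Weil basis come from ordinary logarithmic forms: see Hajdu–Herendi [HH] over $\mathbb Q$, and [BEG], [B+] over number fields. For Mordell curves they also come from modularity [KM]. All these bounds contain a fixed positive power of the largest norm in $S$. For unit equations, Le Fourn [LF] and Győry [Gy] replace the largest norm by the third largest. For fixed $E/K$ and general $S$, the best bounds I know of still have the shape $\exp(c\Sigma_S)$.

Subexponential bounds are known for related problems. Pasten [P1] gives one for proximity functions at a fixed place. For the equation $a+b=c$ over $\mathbb Q$, with $\Sigma=\log\operatorname{rad}(abc)$, Zhang [Zh] has proposed a proof of $\log c\le\exp(o(\Sigma))$. Pasten [P4] improved this to $\exp(O(\Sigma/\log\Sigma))$. An extension of that result to number fields would give $h_x(Q)\le\exp(O(\Sigma/\log\Sigma))$ by $2$-descent. Theorem 1 below saves a power of $\Sigma$, so it goes beyond such an extension as well.

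### New results

Call $\beta\in(0,1]$ *admissible* if, as $y\to\infty$, there are at least $y^{1-o(1)}$ primes $\ell\le y$ such that $\ell-1$ has no prime factor above $y^\beta$. Throughout, $\theta$ is a real number with
$$\theta>\frac2{4-\beta}\quad\text{for some admissible }\beta .$$

| Admissible $\beta$ | Source | Permitted $\theta$ |
|---|---|---|
| $1$ | Chebyshev's estimate | any $\theta>2/3$ |
| $0.2961$ | Baker–Harman [BH] | $\theta=0.54$ |
| any $\beta>0$ | the preprint [OA] | any $\theta>1/2$ |

Only the last row depends on [OA].

**Theorem 1.** *There is a constant $c=c(E/K_0,\theta)$ such that, for all $K$ with $r\ge1$ and all $S$, every $S$-integral point $Q\in E(K)$ satisfies*
$$h_x(Q)\le C_{E,K}^{\,3}\exp\{c\,(r+d+\log D_K)^3\,\Sigma^{\theta}\}.$$
*In particular this holds with $\theta=0.54$. For $\theta>2/3$, the constant $c$ is effectively computable.*

Unlike (1), this bound involves $D_K$. For each $K$ it is smaller than (1) once $\Sigma_S$ is large.

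**Theorem 2.** *There is a constant $c=c(E,K,\theta)$ such that every $S$-integral point $Q\in E(K)$ satisfies*
$$h_x(Q)\le \exp(c\,\Sigma^\theta)\prod_{v\in S}(\log 3\mathrm Nv)^{c}.$$
*For $\theta>2/3$, the constant $c$ is effectively computable without any knowledge of $E(K)$. In particular, for an effectively computable $c'=c'(E,K)$,*
$$h_x(Q)\le\exp\Big(c'\,\frac{\Sigma\log\log\Sigma}{\log\Sigma}\Big).$$

**Corollary 3.** *Let $K=\mathbb Q$, let $P\in E(\mathbb Q)$ have infinite order, and let $D_n$ be the denominator of $x(nP)$. Then $\operatorname{rad}(D_n)\ge\exp((\log n)^{1.85})$ for all large $n$.*

### Method

A lower bound for one $v$-adic linear form in logarithms costs a factor $\mathrm Nv$. For $t$ independent forms that are small simultaneously, the cost is only $(\mathrm Nv)^{1/t}$ (Section 2). If $Q$ is $v$-adically close to $O$, its division points supply one small form for each Frobenius orbit of torsion points (Section 4). Since multiplication on $E$ is étale, the discriminants of the fields that occur are bounded independently of $S$. This handles the large primes of $S$. Known estimates handle the other places.

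Several ingredients are borrowed.

- The exponent $1/t$ for simultaneous forms goes back to Loxton [Lo]; see also Gaudron [Ga]. We prove the version we need by Schneider's method in several variables [Wa], using Laurent's interpolation determinants and the elimination device of [LMN].
- The use of units on unramified covers in Baker's method is classical; see [Bi].
- Collecting the less important primes into a single generator follows [P2].

### Conventions

Absolute values $|\cdot|_w$ extend the standard ones on $\mathbb Q$. For a place $w$ of a number field $F$, put $n_w=[F_w:\mathbb Q_w]/[F:\mathbb Q]$, so that $h(\gamma)=\sum_wn_w\log^+|\gamma|_w$. Let $p_w$ be the residue characteristic, with $p_w=1$ if $w$ is archimedean. Unless stated otherwise, implied constants are effective and depend only on $E/K_0$.

## 2. Simultaneous $p$-adic linear forms

The notation of this section is independent of the rest of the paper. For a subset $\mathcal E$ of an abelian group, $\mathcal E[j]$ is the set of sums of $j$ elements of $\mathcal E$, with $\mathcal E[0]=\{0\}$. The following is a special case of the standard zero estimate [Ph].

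**Lemma 4.** *Let $V$ be a vector space of dimension $\mu\ge1$ over $\overline{\mathbb Q}$, and let $\mathcal E\subset V$ be a finite set containing $0$. Suppose a nonzero polynomial $f$ of degree at most $U$ vanishes on $\mathcal E[\mu]$. Then $\mathcal E$ is covered by at most $U^{\mu-\mu_1}$ cosets of a subspace of some dimension $\mu_1<\mu$.*

*Proof.* Put $X_j=\{x: f(x+e)=0\text{ for all }e\in\mathcal E[j]\}$. Then $0\in X_\mu\subset\dots\subset X_0\ne V$, so $\dim X_j=\dim X_{j+1}$ for some $j<\mu$. Let $Y$ be an irreducible component of $X_{j+1}$ of this dimension. Its stabilizer under translation is a linear subspace $V_1$, of dimension $\mu_1<\mu$.

The set $\{z:Y+z\subset X_j\}$ contains $\mathcal E$. Each such $Y+z$ is a component of $X_j$, so this set is a finite union of cosets of $V_1$. It is defined by polynomials of degree at most $U$. By Bézout's inequality there are at most $U^{\mu-\mu_1}$ cosets. ∎

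**Proposition 5.** *Let $p$ be an odd prime. Let $\mathbb K/\mathbb Q_p$ be a finite unramified extension whose residue field has $q$ elements, and normalize $\operatorname{ord}p=1$. Let $F\subset\mathbb K$ be a number field of degree at most $D$. Let $\alpha_1,\dots,\alpha_n\in F^\times$ and $H_i\ge\max\{1,h(\alpha_i)\}$. Write $\alpha^a=\prod_i\alpha_i^{a_i}$ for $a\in\mathbb Z^n$.*

*Let $b_1,\dots,b_t\in\mathbb Z^n$, with $t\geq1$, be such that $\alpha^{b_1},\dots,\alpha^{b_t}$ are multiplicatively independent and*
$$\operatorname{ord}(\alpha^{b_j}-1)\ge U\ge1\qquad(1\le j\le t).$$
*If $Z\ge\max\{3,U,|b_1|_\infty,\dots,|b_t|_\infty\}$, then*
$$U^t\le q\,\big(2^{15}n^5D^3\log(nZ)\big)^n\,H_1\cdots H_n .$$

*Proof.* We use Liouville's inequality in the form
$$|\operatorname{ord}\gamma|\le|\operatorname{ord}\gamma|\log p\le Dh(\gamma)\qquad(\gamma\in F^\times).\tag{2}$$
Replacing each $\alpha_i$ by $\alpha_ip^{-\operatorname{ord}\alpha_i}$ leaves the units $\alpha^{b_j}$ unchanged. By (2), it multiplies heights by at most $2D$. So it suffices to assume that the $\alpha_i$ are units of $\mathbb K$ and to prove
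$$U^t\le qC^n\Omega,\qquad\text{where } \Omega=\prod_iH_i,\quad G=n\log(nZ),\quad C=2^{14}n^4D^2G.$$

Suppose this fails. Since $t\le n$, the number $R=U/C$ satisfies $1<R\le Z$. Put
$$L_0=\lceil120Dn^3R\rceil,\qquad L_2=\lceil30DG\rceil,\qquad L_1=4nL_2,\qquad J=L_0L_2 .$$
Then
$$4nJ=L_0L_1\le15004\,n^4D^2GR<U,\qquad\text{and so}\qquad U-G\ge J.\tag{3}$$

*Step 1: many exponent vectors.* Let $\mathcal B=\{a\in\mathbb Z^n:0\le a_i\le R/H_i\}$. Let $W_0\subset\mathbb Q^n$ be spanned by the differences $a-a'$ with $a,a'\in\mathcal B$ and $\alpha^a=\alpha^{a'}$. For every integer vector $a\in W_0$, the number $\alpha^a$ is a root of unity. Hence the sum
$$W=W_0\oplus\mathbb Qb_1\oplus\dots\oplus\mathbb Qb_t$$
is direct. Put $\nu=n-\dim W$, so that $\nu\le n-1$.

Choose a coordinate subspace complementary to $W_0$. It has dimension $\nu+t$ and contains at least $R^{\nu+t}/\Omega$ points of $\mathcal B$. The map $a\mapsto\alpha^a$ is injective on these points. By the pigeonhole principle they include a set $\mathcal B'$ on which $\alpha^a$ is constant modulo $p$, with
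$$|\mathcal B'|\ge R^{\nu+t}/(q\Omega)>U^\nu .\tag{4}$$

*Step 2: coordinates modulo $W$.* The map $u(a)=\log\alpha^a$, where $\log$ is the $p$-adic logarithm, is additive on $\mathbb Z^n$. The space $W$ has a basis of integer vectors $c_j$ with $|c_j|_\infty\le Z$ and $\operatorname{ord}u(c_j)\ge U$. Complete it to a basis of $\mathbb Q^n$ by standard basis vectors $e_1,\dots,e_\nu$. Let $\Delta_0$ be the determinant of this basis, so $|\Delta_0|\le e^G$. By Cramer's rule,
$$\Delta_0a=\sum_{i=1}^\nu z_i(a)e_i+\sum_jy_j(a)c_j,$$
where $z_i,y_j$ are linear forms with integer coefficients, and $|z_i(a)|\le e^G$ when $|a|_\infty\le Z$.

Put $z=(z_1,\dots,z_\nu)$ and $\phi(X)=\Delta_0^{-1}\sum_i u(e_i)X_i$. By (3),
$$\operatorname{ord}\big(u(a)-\phi(z(a))\big)\ge U-G\ge J\qquad(a\in\mathbb Z^n).\tag{5}$$

*Step 3: a minimal subspace.* Choose an affine subspace of $\mathbb Q^\nu$, of least possible dimension $\mu$, that contains $z(a)$ for more than $U^\mu$ elements $a\in\mathcal B'$. It exists by (4). Subtract one of these elements from all of them. We obtain a set $\mathcal A\subset\mathbb Z^n$ containing $0$ and a linear space $V\supset z(\mathcal A)$ of dimension $\mu$, with the following properties.

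- We have $|\mathcal A|>U^\mu$.
- An affine subspace of dimension $\mu_1<\mu$ contains $z(a)$ for at most $U^{\mu_1}$ elements $a\in\mathcal A$.
- For $a\in\mathcal A$ the numbers $\alpha^a$ are distinct and congruent to $1$ modulo $p$. Moreover $h(\alpha^a)\le nR$ and $|a|_\infty\le Z$.

The second property also holds for affine subspaces over $\overline{\mathbb Q}$, as one sees by passing to the affine span of their rational points.

If $\mu=0$, take $a\in\mathcal A\setminus\{0\}$. Then $z(a)=0$, and (5) and (2) give
$$J\le\operatorname{ord}u(a)=\operatorname{ord}(\alpha^a-1)\le D(nR+1),$$
which is false. So $\mu\ge1$. Lemma 4 and the first two properties now show:
$$\text{no nonzero polynomial on $V$ of degree $\le U$ vanishes on }z(\mathcal A[\mu]).\tag{6}$$

*Step 4: a nonzero determinant.* Select $\mu$ of the coordinates $z_i$ that form a coordinate system on $V$. Let $z^\sigma$ run over the monomials of degree at most $L_0$ in them. Consider the matrix
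$$\big(z(a)^\sigma\alpha^{la}\big),$$
with rows indexed by the pairs $(\sigma,l)$, $0\le l<L_1$, and columns indexed by $a\in\mathcal A[\mu+1]$. It has $N=L_1\binom{L_0+\mu}{\mu}$ rows. We claim that they are linearly independent.

If not, there is a relation $\sum_{l\in\Lambda}P_l(z(a))\alpha^{la}=0$ on $\mathcal A[\mu+1]$, where $\Lambda\neq\emptyset$ and the $P_l$ are nonzero polynomials on $V$ of degree at most $L_0$. Since $\alpha^a$ takes more than $L_1$ values on $\mathcal A$, there are $a^{(j)}\in\mathcal A$, for $j\in\Lambda$, with $\det(\alpha^{la^{(j)}})_{j,l\in\Lambda}\ne0$. Put
$$f(X)=\det\big(P_l(X+z(a^{(j)}))\,\alpha^{la^{(j)}}\big)_{j,l\in\Lambda}.$$
The top homogeneous part of $f$ is $\det(\alpha^{la^{(j)}})$ times the product of the top parts of the $P_l$. So $f\ne0$ and $\deg f\le L_0L_1<U$. For $a\in\mathcal A[\mu]$, the matrix defining $f(z(a))$ annihilates the nonzero vector $(\alpha^{la})_l$. Hence $f(z(a))=0$, contradicting (6).

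This proves the claim. Let $\mathcal D\in F$ be a nonzero $N\times N$ minor.

*Step 5: the valuation of $\mathcal D$.* For $a\in\mathcal A[\mu+1]$ we have $\operatorname{ord}u(a)\ge1$ and $\alpha^{la}=\exp(lu(a))$. By (5), also $\operatorname{ord}\phi(z(a))\ge1$. Since $\operatorname{ord}(j!)\le j/2$, it follows from (5) that
$$z(a)^\sigma\alpha^{la}=z(a)^\sigma\sum_{j<J}\frac{(l\,\phi(z(a)))^j}{j!}+(\text{a term of valuation}\ge J/2),$$
and the first term on the right is integral.

Take linear coordinates $Y_1,\dots,Y_\mu$ on $V\otimes\mathbb K$ in which $\phi$ is a multiple of $Y_1$. For $j<J$, the polynomial $z^\sigma\phi^j$ has degree less than $L_0+J\le 2J$ in $Y_1$, and total degree at most $L_0$ in the other variables. So the matrix of first terms has rank at most
$$2J\binom{L_0+\mu-1}{\mu-1}=\frac{2J\mu N}{(L_0+\mu)L_1}\le\frac N2 .$$
Expanding $\mathcal D$ multilinearly in the rows gives $\operatorname{ord}\mathcal D\ge NJ/4$.

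*Step 6: the height of $\mathcal D$.* Since $\mu+1\le n$, each column index $a$ satisfies $|z_i(a)|\le ne^G\le e^{2G}$ and $h(\alpha^a)\le n^2R$. The determinant $\mathcal D$ is an integer polynomial in the $N$ numbers $\alpha^a$. It has degree less than $L_1$ in each of them, and the absolute values of its coefficients sum to at most $N!\,e^{2GL_0N}$. Also $\log N\le L_1+nL_0$ and $n\le G$. Hence
$$h(\mathcal D)\le N(\log N+2GL_0+n^2RL_1)\le N(3GL_0+8n^3RL_2)\le \frac{NJ}{5D}.$$
By (2), $\operatorname{ord}\mathcal D\le NJ/5$. This contradicts Step 5. ∎

## 3. Small generators and division points

For a fractional ideal $\mathfrak a$ of a number field, put $\|\mathfrak a\|=\sum_{\mathfrak p}|\operatorname{ord}_{\mathfrak p}\mathfrak a|\log\mathrm N\mathfrak p$. The next lemma adapts the usual construction of fundamental $S$-units [BG]. As in [P3], it matters that the class number and the regulator enter only once.

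**Lemma 6.** *Let $F$ be a number field of degree $e$. Let $\mathfrak a_0,\dots,\mathfrak a_k$ be fractional ideals with pairwise disjoint supports, and let $s\ge k+e+1$. Suppose $\eta\in F^\times$ and the ideal $(\eta)$ lies in the group generated by the $\mathfrak a_j$. Then $\eta=\prod_i\gamma_i^{b_i}$, with at most $s$ elements $\gamma_i\in F^\times$ and integers $b_i$, where*
$$\sum_i\log^+h(\gamma_i)\le\sum_j\log^+\|\mathfrak a_j\|+O(\log D_F+s\log s),$$
$$\log^+|b_i|\le\log^+h(\eta)+O(s\log s).$$
*The implied constants are absolute.*

*Proof.* Discard the trivial $\mathfrak a_j$. Let $\Gamma$ be the group of $\gamma\in F^\times$ such that $(\gamma)=\prod_j\mathfrak a_j^{c_j}$ for some integers $c_j$. Map $\gamma$ to the vector
$$\Big((c_j\|\mathfrak a_j\|)_j,\ ([F_w:\mathbb R]\log|\gamma|_w)_w\Big),$$
where $w$ runs over all archimedean places but one. The kernel is the group of roots of unity. The image is a full lattice of rank $g\le k+e$. Its covolume satisfies $\mathcal V\le h_FR_F\prod_j\|\mathfrak a_j\|$, where $h_F$ and $R_F$ are the class number and the regulator. By the product formula, the $\ell^1$-norm $|\gamma|_1$ of the image satisfies
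$$e\,h(\gamma)\le|\gamma|_1\le2e\,h(\gamma).$$

Minkowski's second theorem, with the usual passage from successive minima to a basis, gives a basis $\gamma_1,\dots,\gamma_g$ with $\prod_i|\gamma_i|_1\le(g!)^2\mathcal V$. Dobrowolski's theorem [Do] gives $|\gamma_i|_1\ge e\,h(\gamma_i)\gg1/e$. Thus $\max\{1,h(\gamma_i)\}\ll e|\gamma_i|_1$. By [EG, (1.5.2)],
$$h_FR_F\le D_F^{1/2}(\log^*D_F)^{e-1}\le\exp O(\log D_F+s\log s).$$
This proves the first estimate.

By Cramer's rule and Hadamard's inequality, the coordinates of $\eta$ in this basis satisfy $|b_i|\le(g!)^2|\eta|_1/|\gamma_i|_1$. This proves the second estimate. Finally, add a root of unity $\gamma_0$ with $b_0=1$. ∎

For $m\ge2$ write $x(mP)=\Phi_m(x(P))/\Psi_m(x(P))$. Here $\Phi_m\in O_{K_0}[X]$ is monic of degree $m^2$, and $\Psi_m\in O_{K_0}[X]$, the square of the $m$-th division polynomial, has degree $m^2-1$.

We use Néron's local heights [Si, Chapter VI] in the following normalization. For each place $w$ there is a function $g_w$ on $E\setminus\{O\}$ with
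$$\big|g_w(P)-\log^+|x(P)|_w\big|\le c_w,\qquad g_w(mP)=m^2g_w(P)-\log|\Psi_m(x(P))|_w\quad(mP\neq O).$$
The constant $c_w$ depends only on $E$ and on the place of $K_0$ below $w$. It is $0$ at finite places $w\nmid\Delta$. Thus $\sum_wn_wc_w\ll1$ in every number field containing $K_0$.

**Lemma 7.** *Let $mR=Q\ne O$ with $Q\in E(K)$. Let $w$ be a place of a finite extension of $K$ over which the points below are defined.*

*(a) We have*
$$\log^+|x(R)|_w\le\log^+|x(Q)|_w+4m^2c_w,$$
$$\big|\log|\Psi_m(x(R))|_w\big|\le m^2\log^+|x(Q)|_w+6m^4c_w .$$

*(b) Suppose $w$ is finite, $w\nmid m\Delta$ and $|x(Q)|_w>1$. Then $|\Phi_m(x(R))|_w$ equals $|x(Q)|_w^{m^2}$ if $R$ reduces to $O$ at $w$, and equals $1$ otherwise.*

*(c) For $T\in E[m]\setminus\{O\}$, the number $\Phi_m(x(T))$ has height $O(m^2)$ and is a unit at every finite $w\nmid m\Delta$.*

*(d) The field $F=K(R)$ has degree at most $m^2$ over $K$ and is unramified over $K$ at all primes not dividing $m\Delta$. Moreover $\log D_F\ll\delta m^2\log^2m$.*

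*Proof.* The two properties of $g_w$ give, for all $x$ (by continuity at the zeros of $\Psi_m$),
$$\Big|\log\max\{|\Phi_m(x)|_w,|\Psi_m(x)|_w\}-m^2\log^+|x|_w\Big|\le2m^2c_w.\tag{7}$$

(a) We have $\log|\Psi_m(x)|_w\le(m^2-1)\log^+|x|_w+2m^2c_w$. At finite places this holds because $\Psi_m$ has integral coefficients. At infinite places it follows from (7) on the unit disc and the maximum principle. For $x=x(R)$, the logarithm of the maximum in (7) equals $\log^+|x(Q)|_w+\log|\Psi_m(x(R))|_w$. These two facts give the first inequality. Substituting it into (7) gives the second.

(b) If $R$ reduces to $O$, then $|x(R)|_w=|x(Q)|_w>1$, because $[m]$ is an isometry of the formal group. The claim follows since $\Phi_m$ is monic. Otherwise $|x(R)|_w\le1$, so the maximum in (7) is $1$. It is attained by $\Phi_m$ because $|x(Q)|_w>1$.

(c) The height of $x(T)$ is $O(1)$, the number $x(T)$ is integral at $w\nmid m\Delta$, and $\Psi_m(x(T))=0$. Now apply (7).

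(d) Multiplication by $m$ is finite étale of degree $m^2$ on the Weierstrass model away from $m\Delta$. This gives the first two assertions. The Dedekind–Hensel bound for the different then gives
$$\log D_F\le m^2\log D_K+dm^2\sum_{p\mid m\mathrm N_{K_0/\mathbb Q}\Delta}(\log p+\log m^2)\ll\delta m^2\log^2m.\qquad∎$$

## 4. Removing the large primes

Call a finite nonempty set $\mathcal M$ of integers $\ge2$ *separated* if, for every ordered pair of distinct $m,m'\in\mathcal M$, some prime divides $m$ but not $m'$. Put
$$M=\max\mathcal M,\qquad N=\operatorname{lcm}\mathcal M,\qquad \tau=\sum_{m\in\mathcal M}\frac{\varphi(m)}{\lambda_0(m)},$$
where $\varphi$ is Euler's function and $\lambda_0(m)=\operatorname{lcm}\{\ell-1:\ell\text{ prime},\ \ell\mid m\}$.

**Proposition 8.** *Let $\mathcal M$ be separated, with $\tau\ge4$. Let $S_1\subset S$ consist of $k$ places whose residue characteristics do not divide $ND_K\mathrm N_{K_0/\mathbb Q}\Delta$. Let $Q\in E(K)\setminus\{O\}$, and suppose*
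$$h_0\ge1+\sum_{v\notin S_1}n_v\log^+|x(Q)|_v ,$$
*where the sum includes the archimedean places. Then*
$$\log^+ h_x(Q)\le2\log h_0+\frac{2\Sigma}{\tau}+O\big((k+\delta M^2)\log^2(N\delta\Sigma)\big).$$

*Proof.* Put
$$H=h_x(Q),\qquad s=k+\delta M^2+1,\qquad \mathcal L=\log(N\delta\Sigma).$$
Since $k\le\Sigma$, we have $\log s\ll\mathcal L$. We may assume
$$H\ge c_1N^4h_0\tag{8}$$
for a large constant $c_1$, as otherwise the conclusion is immediate. We may also delete from $S_1$ the places where $x(Q)$ is integral.

For $v\in S_1$ write $\operatorname{ord}_vx(Q)=-2u_v$, with $u_v$ a positive integer. Then
$$\frac H2\le\frac2d\sum_{v\in S_1}u_v\log\mathrm Nv\le H .$$
Fix $v\in S_1$ for which $U=u_v$ is largest, and put $p=p_v$. We have
$$H/(4\Sigma)\le U\le dH.\tag{9}$$
The prime $p$ is odd and $K_v/\mathbb Q_p$ is unramified. Fix an embedding $\overline K\subset\overline{K_v}$.

*Step 1: many Frobenius orbits.* Let $\mathcal T$ be the set of torsion points whose exact order belongs to $\mathcal M$. The Galois group of $K_v$ acts on $\mathcal T$ through the cyclic group generated by Frobenius. Let $t\le N^2$ be the number of orbits. We show that $t\ge\tau$.

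If $g\in\mathrm{GL}_2(\mathbb F_\ell)$, the order of $g^{\ell-1}$ divides $\ell$ or $\ell+1$. The kernel of $\mathrm{GL}_2(\mathbb Z/\ell^a)\to\mathrm{GL}_2(\mathbb F_\ell)$ is killed by $\ell^{a-1}$. So every element of $\mathrm{GL}_2(\mathbb Z/m)$ has order at most $\lambda_0(m)\,m\prod_{\ell\mid m}(1+1/\ell)$. There are $\varphi(m)\,m\prod_{\ell\mid m}(1+1/\ell)$ points of exact order $m$. They therefore form at least $\varphi(m)/\lambda_0(m)$ orbits. Summing over $m$ gives $t\ge\tau$.

*Step 2: one number close to $1$ for each orbit.* For $m\mid N$, let $R_m$ be the unique point in the kernel of reduction of $E(K_v)$ with $mR_m=Q$. It is algebraic, it is congruent to $O$ modulo $p^U$, and $R_m=(N/m)R_N$. For $T\in\mathcal T$ of order $m$, define
$$\xi_T=\frac{\Phi_m(x(R_m+T))}{\Phi_m(x(T))}=\frac{x(Q)\,\Psi_m(x(R_m+T))}{\Phi_m(x(T))}.\tag{10}$$
Reduction modulo $p^U$ is a group homomorphism, and $T$ does not reduce to $O$ modulo $p$. Hence $x(R_m+T)\equiv x(T)\pmod{p^U}$. By Lemma 7(c), $\xi_T\equiv1\pmod{p^U}$.

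For an orbit $\omega$ with representative $T$, put
$$\xi_\omega=\prod_{T'\in\omega}\xi_{T'}=\mathrm N_{K_v(T)/K_v}(\xi_T).$$
The second equality holds because $R_m\in E(K_v)$. Then $\operatorname{ord}_v(\xi_\omega-1)\ge U$.

The field $L=K([N]^{-1}Q)$ is Galois over $K$, and its Galois group embeds in $E[N]\rtimes\mathrm{GL}_2(\mathbb Z/N)$. All the $\xi_\omega$ lie in $L\cap K_v$, which has degree at most $D=dN^6$ over $\mathbb Q$.

*Step 3: the $\xi_\omega$ are multiplicatively independent.* Fix $T_0\in\mathcal T$, of order $m_0$. It suffices to find a finite place $w$ of $L$ at which $\xi_{T_0}$ is the only non-unit among the $\xi_T$.

Let $N'$ be the largest divisor of $N$ composed of primes dividing $m_0$. Multiplication by $N/m_0$ maps $E[N']$ onto $E[m_0]$. Choose $T^*\in E[N']$ with $(N/m_0)T^*=T_0$, and put $P=R_N+T^*$.

Since $NP=Q$, comparison with the canonical height gives $h_x(P)\ge H/N^2-O(1)$. By Lemma 7(a), the places of $L$ not above $S_1$ contribute at most $h_0+O(N^2)$ to $h_x(P)$. By (8), there is therefore a place $w$ above $S_1$ at which $P$ reduces to $O$.

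Let $T\in\mathcal T$ have order $m$. The point $(N/m)P=R_m+(N/m)T^*$ reduces to $O$ at $w$, and reduction is injective on $E[N]$. So $R_m+T$ reduces to $O$ at $w$ exactly when $T=(N/m)T^*$. This equality forces every prime factor of $m$ to divide $m_0$. Since $\mathcal M$ is separated, it holds exactly when $m=m_0$ and $T=T_0$. By Lemma 7(b) and (c), $w$ has the required property.

*Step 4: factoring the $\xi_\omega$.* Fix an orbit $\omega$ and a representative $T$ of order $m$. Put
$$R=R_m+T,\qquad F=K(R)\subset L\cap K_v(T),\qquad \eta=\Psi_m(x(R))\in F^\times .$$
Let $v'\in S_1$. By Lemma 7(b) and (d), at each prime of $F$ above $v'$ the valuation of $\eta$ is either $2u_{v'}$ or $2u_{v'}(1-m^2)$. Therefore
$$(\eta)=\mathfrak a_0\prod_{v'\in S_1}\mathfrak a_{v'}^{2u_{v'}},$$
where $\mathfrak a_{v'}$ is supported above $v'$ with exponents in $\{1,1-m^2\}$, and $\mathfrak a_0$ is supported away from $S_1$. Each $v'$ thus contributes a single ideal, however it splits in $F$.

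We have $\|\mathfrak a_{v'}\|\le M^4\Sigma$. Lemma 7(a) gives $\|\mathfrak a_0\|\ll dM^6h_0$ and $h(\eta)\ll M^4H$. Lemma 7(d) gives $\log D_F\ll s\mathcal L^2$. By Lemma 6, $\eta=\prod_i\gamma_i^{b_i}$ with at most $s$ elements $\gamma_i\in F^\times$, where
$$\sum_i\log^+h(\gamma_i)\le\log h_0+O(s\mathcal L^2),\qquad\log^+|b_i|\le\log H+O(s\mathcal L).$$

Apply $\mathrm N_\omega=\mathrm N_{K_v(T)/K_v}$ to (10). This gives
$$\xi_\omega=x(Q)^{|\omega|}\cdot\mathrm N_\omega\big(\Phi_m(x(T))\big)^{-1}\cdot\prod_i\mathrm N_\omega(\gamma_i)^{b_i}.\tag{11}$$
Each norm in (11) is a product of $|\omega|\le M^2$ conjugates of its argument. So it lies in $L\cap K_v$, and its height is at most $M^2$ times the height of its argument.

*Step 5: conclusion.* Let $\alpha_1,\dots,\alpha_n$ consist of $x(Q)$, listed once, and the norms occurring in (11) for all $t$ orbits. Then $n\le1+t(s+1)$. By Step 4 and Lemma 7(c),
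$$\sum_{i=1}^n\log^+h(\alpha_i)\le\log H+t\log h_0+O(ts\mathcal L^2).$$

Apply Proposition 5 to the $t$ numbers $\xi_\omega$, with $\mathbb K=K_v$ and $q=\mathrm Nv\le e^\Sigma$. By (9) and Step 4 we may take $\log Z=\log H+O(s\mathcal L)$. Then
$$\log\big(2^{15}n^5D^3\log(nZ)\big)\ll\mathcal L+\log\log H.$$
Taking logarithms in Proposition 5 and dividing by $t$, we obtain
$$\log U\le\frac{\Sigma+\log H}t+\log h_0+O(s\mathcal L^2+s\log\log H).$$
By (9) and $t\ge\tau\ge4$, there is a constant $c_2\geq 1$ with
$$\tfrac34\log H\le\log h_0+\Sigma/\tau+O(s\mathcal L^2)+c_2s\log\log H .$$
Finally, $c_2s\log\log H\le\frac14\log H+c_2s\log(4c_2s)$. The proposition follows. ∎

## 5. From local bounds to a global bound

In this section, implied constants may also depend on $\beta$, $\theta$ and $\varepsilon$. They are effective when $\beta=1$. The next construction follows Erdős's method of multiplying primes $\ell$ with $\ell-1$ smooth.

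**Lemma 9.** *Let $\beta$ be admissible and $\varepsilon>0$. For all large $X$ there is a separated set $\mathcal M$ with*
$$M\le X,\qquad\log N\ll(\log X)^{1/\beta},\qquad\tau\ge X^{2-\beta-\varepsilon}.$$

*Proof.* If $\beta=1$, take $\mathcal M=\{2^j\}$ with $X/2<2^j\le X$. Then $\tau=2^{j-1}>X/4$.

Let $\beta<1$. Put $y=(\log X/\log\log X)^{1/\beta}$ and $j=\lfloor\log X/\log y\rfloor$. Then $j\sim\beta y^\beta$ and $X^{1-o(1)}\le y^j\le X$.

Consider the primes $\ell\le y$ for which $\ell-1$ has no prime factor above $y^\beta$, and let $\mathcal P$ be the larger half of them. Then $|\mathcal P|\ge y^{1-o(1)}$, and every $\ell\in\mathcal P$ satisfies $\ell-1\ge y^{1-o(1)}$.

Let $\mathcal M$ be the set of products of $j$ distinct primes of $\mathcal P$. It is separated, $M\le X$, and $\log N\le\sum_{\ell\le y}\log\ell\ll y$. Moreover
$$|\mathcal M|\ge(|\mathcal P|/j)^j\ge X^{1-\beta-o(1)}.$$
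Every $m\in\mathcal M$ satisfies
$$\varphi(m)\ge X^{1-o(1)},\qquad\lambda_0(m)\le y^{\pi(y^\beta)}=\exp O(y^\beta)=X^{o(1)}.$$
Hence $\tau\ge X^{2-\beta-o(1)}$. ∎

**Proposition 10.** *Let $Q\in E(K)$ be $S$-integral, with $H=h_x(Q)\ge3$. Suppose $\mathcal C,\rho\ge1$ are such that*
$$\log^+|x(Q)|_v\le\mathcal C\,p_v^{\,\rho}\,(\log H)^2\qquad\text{for every place $v$ of $K$.}\tag{12}$$
*Then $\log H\le3\log\mathcal C+O\big((\rho+\delta)\,\delta\,\Sigma^\theta\big)$.*

*Proof.* Choose $0<\varepsilon<1/2$ with $(2+\varepsilon)/(4-\beta)<\theta$. Apply Lemma 9 with $X=X_0\Sigma^{1/(4-\beta)}$, where $X_0$ is a large constant. We obtain a separated set with $\tau\ge4$ and
$$\Sigma/\tau\le\Sigma^\theta,\qquad M^2\ll\Sigma^{2/(4-\beta)},\qquad\log N\ll(\log\Sigma)^{1/\beta}.$$

Put $Y=e^{\sqrt\Sigma}ND_K|\mathrm N_{K_0/\mathbb Q}\Delta|$, so that $\log Y\ll\delta\sqrt\Sigma$. Let $S_1=\{v\in S:p_v>Y\}$. This set satisfies the hypothesis of Proposition 8, and $k\le\Sigma/\log Y\le\sqrt\Sigma$.

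Since $Q$ is $S$-integral, a place outside $S_1$ contributes to $h_x(Q)$ only if $p_v\le Y$. There are at most $Y$ such places of $\mathbb Q$, and the weights $n_v$ above each of them sum to $1$. By (12) we may take
$$h_0=2\,\mathcal C\,Y^{\rho+1}(\log H)^2.$$
Also $\log^2(N\delta\Sigma)\ll\delta(\log\Sigma)^{2/\beta}$ and $\theta>2/(4-\beta)>1/2$. Proposition 8 now gives
$$\log H\le2\log\mathcal C+4\log\log H+O\big((\rho+\delta)\,\delta\,\Sigma^\theta\big).$$
Since $4\log\log H\le\frac13\log H+O(1)$, the result follows. ∎

## 6. Proofs of the theorems

We may assume that $H=h_x(Q)$ exceeds a large constant. In particular $Q$ is not torsion. It remains to verify (12).

### Proof of Theorem 1

Write $Q=\sum_i m_iQ_i+(\text{torsion})$ and put $\mathsf m=\max_i|m_i|$. We use Propositions 4.1 and 4.3 of [BS], which are deduced there from the bounds of David and Hirata-Kohno for linear forms in elliptic logarithms. Together they state that, for every place $v$ of $K$,
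$$\begin{aligned}\log|x(Q)|_v\le{}& \kappa_1^{r^2}r^{2r^2}d^{9r+14}(\log^*d)^{r+5}(\log^*\hat H)^{r+5}\prod_{i=1}^r\max\{1,\hat h(Q_i)\}\\&\times p_v^{\,8r^2+\kappa_1dr}\,(\log^*\mathsf m)(\log_2^*\mathsf m),\end{aligned}$$
with an effective constant $\kappa_1=\kappa_1(E/K_0)$.

Every eigenvalue of the height pairing matrix of $Q_1,\dots,Q_r$ is at most $r\hat H$. So the least eigenvalue is at least $\mathrm{Reg}/(r\hat H)^{r-1}$, and $\mathsf m^2\le\hat h(Q)(r\hat H)^{r-1}/\mathrm{Reg}$. As $\hat h(Q)\ll H$, this gives
$$\log^*\mathsf m\ll r^2(\log H)(\log^*\hat H)\log^*(\mathrm{Reg}^{-1}),$$
$$\log^*_2\mathsf m\ll r(\log H)(\log_2^*\hat H)\log_2^*(\mathrm{Reg}^{-1}).$$
Hence, for $\kappa$ large enough, (12) holds with $\mathcal C=C_{E,K}$ and $\rho=8r^2+\kappa_1dr$. Since $(\rho+\delta)\delta\ll(r+\delta)^3$, Proposition 10 proves the theorem. ∎

### Proof of Theorem 2

Here constants may also depend, effectively, on $K$. We use the following consequence of the theorems of Matveev and Yu, due to Evertse and Győry [EG, Theorem 4.2.1]; see also [P3, §2].

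> Let $w$ be a place of a number field $F$ of degree $e$. Let $\gamma\ne1$ lie in the group generated by $\gamma_1,\dots,\gamma_n\in F^\times$, with $n\geq1$, and the roots of unity of $F$. Then
> $$-\log|1-\gamma|_w\le c(e)^n\,p_w^{\,e}\,\log^*h(\gamma)\prod_{i=1}^n\max\{1,h(\gamma_i)\},\tag{13}$$
> where $c(e)$ is effectively computable.

Let $F=K([2]^{-1}Q)$. It has degree at most $24$ over $K$ and is unramified over $K$ at primes not dividing $\Delta$. So $D_F\ll1$. The field $F$ contains the roots $e_1,e_2,e_3$ of $X^3+AX+B$.

Let $v$ be a place of $K$ and let $w$ be a place of $F$ above it. The four numbers $x(R)$ with $2R=Q$ are the roots of $\Phi_2-x(Q)\Psi_2$, so their sum is $4x(Q)$. One of them, say $z$, therefore satisfies $|z|_w\ge|x(Q)|_w/4$. Put
$$\gamma=\frac{z-e_1}{z-e_2},\qquad\text{so that}\qquad1-\gamma=\frac{e_1-e_2}{z-e_2}.$$
Then $h(\gamma)\ll H$ and
$$\log^+|x(Q)|_v\le\max\{0,-\log|1-\gamma|_w\}+O(1).\tag{14}$$
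At a prime that does not divide $\Delta$ and is not above $S$, Lemma 7(a) shows that $z$ is integral and that $\Psi_2(z)=4\prod_i(z-e_i)$ is a unit. So $\gamma$ is a unit there.

Let $S_0$ be the set of primes of $F$ that divide $\Delta$ or have norm at most $\sqrt{D_F}$. The $S_0$-units are generated by $O(1)$ elements of height $O(1)$. Let $\mathfrak P\notin S_0$ lie above $v'\in S$. By Minkowski's bound there is an integral ideal $\mathfrak b$ of norm at most $\sqrt{D_F}$ such that $\mathfrak{Pb}=(\gamma_{\mathfrak P})$ is principal. After multiplying by a unit, we have $h(\gamma_{\mathfrak P})\ll\log3\mathrm Nv'$.

The elements $\gamma_{\mathfrak P}$ and the $S_0$-units generate a group containing $\gamma$. There are at most $24$ primes $\mathfrak P$ above each $v'$, and $\log 3\mathrm Nv'\ge\log6>1$. So (13) and (14) give (12) with
$$\rho=24d,\qquad\mathcal C=c_3\prod_{v'\in S}(\log3\mathrm Nv')^{c_3},$$
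where $c_3=c_3(E,K)$ is effective. Proposition 10 gives the first assertion.

For the last assertion take $\theta=0.7$ and $\beta=1$. At most $d\sqrt\Sigma$ places have $\mathrm Nv\le\sqrt\Sigma$, and each of them has $\log\log3\mathrm Nv\ll\log\log\Sigma$. Every other place satisfies
$$\log\log3\mathrm Nv\ll\frac{\log\log\Sigma}{\log\Sigma}\log\mathrm Nv.$$
Hence $\sum_{v\in S}\log\log3\mathrm Nv\ll\Sigma\log\log\Sigma/\log\Sigma$, as required. ∎

### Proof of Corollary 3

Let $S$ be the set of primes dividing $D_n$. Then $nP$ is $S$-integral, $\Sigma_S=\log\operatorname{rad}(D_n)$, and $h_x(nP)\gg_P n^2$ for large $n$. Theorem 1 with $\theta=0.54$ gives $\log n\ll_{E,P}\Sigma^{0.54}$. Since $1/0.54>1.85$, the corollary follows. ∎

## References

- [BH] R. C. Baker, G. Harman, *Shifted primes without large prime factors*, Acta Arith. 83 (1998), 331–361.
- [B+] A. Bérczes, Y. Bugeaud, K. Győry, J. Mello, A. Ostafe, M. Sha, *Explicit bounds for the solutions of superelliptic equations over number fields*, arXiv:2310.09704.
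- [BEG] A. Bérczes, J.-H. Evertse, K. Győry, *Effective results for hyper- and superelliptic equations over number fields*, arXiv:1301.7168.
- [Bi] Yu. Bilu, *Effective analysis of integral points on algebraic curves*, Israel J. Math. 90 (1995).
- [BS] V. Bosser, A. Surroca, *Upper bound for the height of $S$-integral points on elliptic curves*, Ramanujan J. 32 (2013). Numbering follows arXiv:1208.2693.
- [BG] Y. Bugeaud, K. Győry, *Bounds for the solutions of unit equations*, Acta Arith. 74 (1996), 67–80.
- [Do] E. Dobrowolski, *On a question of Lehmer and the number of irreducible factors of a polynomial*, Acta Arith. 34 (1979).
- [EG] J.-H. Evertse, K. Győry, *Unit Equations in Diophantine Number Theory*, Cambridge University Press, 2015.
- [Ga] É. Gaudron, *Minorations simultanées de formes linéaires de logarithmes de nombres algébriques*, Bull. Soc. Math. France 142 (2014).
- [Gy] K. Győry, *Bounds for the solutions of $S$-unit equations and decomposable form equations II*, arXiv:1901.11289.
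- [HH] L. Hajdu, T. Herendi, *Explicit bounds for the solutions of elliptic equations with rational coefficients*, J. Symbolic Comput. 25 (1998).
- [KM] R. von Känel, B. Matschke, *Solving $S$-unit, Mordell, Thue, Thue–Mahler and generalized Ramanujan–Nagell equations via Shimura–Taniyama conjecture*, arXiv:1605.06079.
- [LMN] M. Laurent, M. Mignotte, Yu. Nesterenko, *Formes linéaires en deux logarithmes et déterminants d'interpolation*, J. Number Theory 55 (1995).
- [LF] S. Le Fourn, *Tubular approaches to Baker's method for curves and varieties*, Algebra Number Theory 14 (2020).
- [Lo] J. H. Loxton, *Some problems involving powers of integers*, Acta Arith. 46 (1986).
- [OA] OpenAI, *Weighted dilation graphs, smooth shifted primes and totient fibers*, preprint, 24 September 2026, github.com/openai/math.
- [P1] H. Pasten, *On the arithmetic case of Vojta's conjecture with truncated counting functions*, arXiv:2205.07841.
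- [P2] H. Pasten, *The largest prime factor of $n^2+1$ and improvements on subexponential ABC*, Invent. Math. 236 (2024).
- [P3] H. Pasten, *Power-saving bounds for Thue–Mahler and Mordell equations*, arXiv:2608.23559.
- [P4] H. Pasten, *A bound related to the $abc$ conjecture*, arXiv:2612.02284.
- [Ph] P. Philippon, *Lemmes de zéros dans les groupes algébriques commutatifs*, Bull. Soc. Math. France 114 (1986).
- [Si] J. H. Silverman, *Advanced Topics in the Arithmetic of Elliptic Curves*, Springer, 1994.
- [Wa] M. Waldschmidt, *Minorations de combinaisons linéaires de logarithmes de nombres algébriques*, Canad. J. Math. 45 (1993), 176–224.
- [Zh] R. Zhang, *A subexponential upper bound for $\log c$ in the $abc$ conjecture*, preprint, 2026, as described in [P4].
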